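\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[margin=3cm]{geometry}
\DeclarePairedDelimiter\floor{\lfloor}{\rfloor}
\DeclarePairedDelimiter\spn{\langle}{\rangle}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{claim}{Claim}
\newenvironment{claimproof}{\begin{proof}[Proof of claim]}{\end{proof}}

\begin{document}

\title[Linkage theorems for $d$-polytopes]{A linkage theorem for $d$-polytopes with many vertices, and the least linkedness in every dimension}
\author{Claude}
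\date{Autonomous unpublished manuscript}

\begin{abstract}
Larman and Mani asked in 1970 whether the graph of every $d$-polytope is $\floor{d/2}$-linked, and Gallivan found counterexamples. We prove that each dimension has only finitely many counterexamples up to combinatorial equivalence: every $d$-polytope with sufficiently many vertices is $\floor{d/2}$-linked. This answers a question of Werner and Wotzlaw.

We also prove that, for every $d\ge1$, every $d$-polytope is $\floor{(2d+3)/5}$-linked. In particular, every $6$-polytope is $3$-linked, which settles a second problem of Werner and Wotzlaw. Both linkedness bounds are best possible.
\end{abstract}

\maketitle

\section{Introduction}

Take $2k$ distinct vertices of a graph, called \textit{terminals}, and arrange them in $k$ pairs. The two terminals of a pair are \textit{partners}. A \textit{linkage} is a set of $k$ vertex-disjoint paths, one joining each pair. A graph with at least $2k$ vertices is \textit{$k$-linked} if every choice of $k$ pairs has a linkage. A convex polytope $P$ is $k$-linked if its graph $G(P)$ is.

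Larman and Mani~\cite{LarMan70} proved that simplicial $d$-polytopes are $\floor{(d+1)/2}$-linked and that all $d$-polytopes are $\floor{(d+1)/3}$-linked. They asked whether all $d$-polytopes are $\floor{d/2}$-linked; see also \cite[Prob.~20.2.6]{Kal04}. Gallivan~\cite{Gal85} showed that they are not. Let $k(d)$ be the largest $k$ such that every $d$-polytope is $k$-linked. Then
\begin{equation}\label{eq:known}
\floor{(d+2)/3}\le k(d)\le\floor{(2d+3)/5}.
\end{equation}
The lower bound is due to Werner and Wotzlaw~\cite{WerWot11}. The upper bound comes from Gallivan's examples, which are multifold pyramids over joins of quadrilaterals.

The question of Larman and Mani has a positive answer for cubical polytopes~\cite{BuiPinUgo21}, and for polytopes of minimum degree at least $5d$ by a theorem of Thomas and Wollan~\cite{ThoWol05}. Gallivan's examples have very few vertices, and this led Werner and Wotzlaw to the following questions.

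\begin{problem}[{\cite[Probs.~1 and 2]{WerWot11}}]\label{prob}\leavevmode
\begin{enumerate}[{\rm (i)}]
\item Is there a number $N(d)$ such that every $d$-polytope with at least $N(d)$ vertices is $\floor{d/2}$-linked?
\item Is every $6$-polytope $3$-linked?
\end{enumerate}
\end{problem}

We answer both affirmatively.

\begin{theorem}\label{thm:many}
For each $d\ge2$ there is a number $N(d)$ such that every $d$-polytope with at least $N(d)$ vertices is $\floor{d/2}$-linked.
\end{theorem}

\begin{theorem}\label{thm:all}
For each $d\ge1$, every $d$-polytope is $\floor{(2d+3)/5}$-linked. Hence $k(d)=\floor{(2d+3)/5}$.
\end{theorem}

The value $\floor{d/2}$ in Theorem~\ref{thm:many} cannot be raised for any number of vertices exceeding $d+1$ \cite[Thm.~2.3]{WerWot11}. Werner and Wotzlaw also asked whether one may take $N(d)=3\floor{d/2}$. We do not decide this; our proof gives $\log\log N(d)=O(d\log d)$. By Theorem~\ref{thm:all}, the original question of Larman and Mani has a positive answer precisely when $d\le7$, $d=9$, or $d=11$. The dimensions $6$, $9$, and $11$ were left open by \eqref{eq:known}.

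Connectivity and size alone do not yield Theorem~\ref{thm:many}. Large $(2k+3)$-connected graphs of bounded tree-width are $k$-linked~\cite{FKMPW14}. But the join of $K_{2k-4}$ with a $5$-connected planar graph that is not a triangulation is $(2k+1)$-connected and is not $k$-linked.

Our approach resembles one used in lower bound theorems for face numbers. Pineda-Villavicencio, Tritama, Wang, and Yost~\cite{PTWY24}, building on Xue~\cite{Xue21}, work through a list of vertices and account for each one in a vertex figure. They single out a nonpyramidal vertex and treat multifold pyramids separately. We work with paths instead of faces. We choose a nonpyramidal vertex, move the terminals into its vertex figure, and replace the polytope by a pyramid over that figure (Lemma~\ref{lem:routing}). The move may destroy some edges, but each destroyed edge raises the rank of the set of terminals.

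We also use three older ideas: Gr\"unbaum's subdivision of the graph of a vertex figure \cite[Sec.~11.1]{Gru03}, Balinski's hyperplane argument~\cite{Bal61}, and the extremal choice of paths in the proof of the Larman--Mani bound (see \cite[Lem.~2.1]{WerWot11}).

\section{Known results and auxiliary constructions}

We place a $d$-polytope $P$ in an affine hyperplane of $\R^{d+1}$ that misses the origin, and write $\spn{X}$ for the linear span of $X$. For a linear subspace $Z$, let
\[\rk_Z(X):=\dim\bigl((Z+\spn{X})/Z\bigr),\]
and let $G(P,Z)$ be the graph formed by the vertices and edges of $P$ that are disjoint from $Z$. Thus $G(P,0)=G(P)$.

Balinski~\cite{Bal61} proved that $G(P)$ is $d$-connected. We also need the statement behind his proof.

\begin{lemma}[{Sallee~\cite[Thm.~3.1]{Sal67}}]\label{lem:positive}
Let $\ell$ be a linear function that is positive at some vertex of $P$. The vertices with $\ell>0$ induce a connected subgraph of $G(P)$, and every vertex with $\ell=0$ has a neighbour among them.
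\end{lemma}

\begin{remark}\label{rmk:exit}
Let $Z\subseteq L$ be subspaces and let $x\in L\setminus Z$ be a vertex. An edge from $x$ to a vertex outside $L$ meets $L$ only in $x$, so it belongs to $G(P,Z)$. By Lemma~\ref{lem:positive}, the neighbours of $x$ span $\R^{d+1}/L$. Hence there are at least $\codim L$ such edges.
\end{remark}

Besides the theorems of Hall and Menger, we use two facts on matroids; see~\cite{Oxl11}.

\begin{theorem}[Perfect; Edmonds]\label{thm:matroid}\leavevmode
\begin{enumerate}[{\rm (i)}]
\item Let $U$ and $Y$ be sets of vertices in a digraph. The subsets of $Y$ that are the sets of ends of disjoint directed paths starting in $U$ are the independent sets of a matroid, called a gammoid.
\item If two matroids on $Y$ have rank functions $r_1,r_2$, then the largest size of a common independent set is $\min_{X\subseteq Y}\bigl(r_1(X)+r_2(Y\setminus X)\bigr)$.
\end{enumerate}
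\end{theorem}

Let $v$ be a vertex of $P$. The projection to $\R^{d+1}/\spn{v}$ maps the cone over $P$ onto the cone over the \textit{vertex figure} $P/v$. A point of $P$ \textit{lies over} a point $y$ of $P/v$ if its image is a positive multiple of $y$. We identify the vertices of $P/v$ with the neighbours of $v$.

An edge $xy$ of $P/v$ corresponds to a $2$-face of $P$ containing $v$. Deleting $v$ from the boundary cycle of that face leaves a path $E_{xy}$ from $x$ to $y$, and exactly one point of $E_{xy}$ lies over each point of the edge $xy$. Consequently, these paths form a subdivision of $G(P/v)$ in $G(P)-v$. For a neighbour $x$ of $v$, we let $E_{vx}$ be the edge $vx$.

Denote by $P^v$ the pyramid over $P/v$, realised in $(\R^{d+1}/\spn{v})\oplus\R$, and call its apex $v$ again. For a subspace $Z$ with $v\notin Z$, put
\[Z_v:=Z+\spn{v},\qquad Z^v:=(Z_v/\spn{v})\oplus0.\]
A vertex is \textit{pyramidal} if it is outside the span of the other vertices, that is, if it is the apex of a pyramid. Such a vertex is adjacent to all the others.

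\begin{remark}\label{rmk:progress}
We have $\dim P^v=\dim P$ and $\codim Z^v=\codim Z$. Pyramidal vertices of $P$ remain pyramidal in $P^v$. So, if $v$ is nonpyramidal, then $P^v$ has fewer nonpyramidal vertices than $P$.
\end{remark}

\section{Moving terminals into a vertex figure}\label{sec:routing}

Let $T$ be a set of paired terminals in $G(P,Z)$, let $v$ be a vertex of $G(P,Z)$, and put $T':=T\setminus\{v\}$. Let $\Gamma:=G(P^v,Z^v)-v$. Let $\Sigma$ consist of the vertices of $\Gamma$ and the vertices of the paths $E_{xy}$ for the edges $xy$ of $\Gamma$. These paths avoid $Z_v$. They lie in $G(P,Z)$, and so do the edges from $v$ to $V(\Gamma)$.

If $xy$ is an edge of $\Gamma$ and some inner vertex of $E_{xy}$ is a terminal, let $u(x,y)$ be the inner terminal nearest to $x$. An \textit{assignment} on a set $S\subseteq V(\Gamma)$ is an injection $f\colon S\to T'$ such that
\begin{itemize}
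\item $f(x)=x$ if $x$ is a terminal, and
\item $f(x)=u(x,y)$ for some $y\in S$ otherwise.
\end{itemize}
A terminal outside $f(S)$ is \textit{stranded} if it lies on $E_{xy}$ for an edge $xy$ of $\Gamma$ with $x,y\in S$. Such an edge is \textit{broken}. A pair is \textit{cut} if it equals $\{f(x),f(y)\}$ for a broken edge $xy$.

\begin{lemma}\label{lem:routing}
Suppose that $|T'|<\codim Z$. Let $S$ be maximal under inclusion among the sets that admit an assignment, and let $f$ be any assignment on $S$, with $\sigma$ stranded terminals. Then $G(P,Z)$ has disjoint paths $M_t$ $(t\in T)$, where $M_t$ runs from $t$ to a vertex $t^*$ of $G(P^v,Z^v)$ and contains no other vertex of that graph, such that $f(x)^*=x$ for $x\in S$ and the following hold.
\begin{enumerate}[{\rm (i)}]
\item $\rk_{Z_v}\{t^*:t\in T'\}\ge\rk_{Z_v}(T'\cap\Sigma)+|T'\setminus\Sigma|+\sigma\ge\rk_{Z_v}(T')+\sigma$.
\item Take a linkage of the pairs $\{s^*,t^*\}$ in $G(P^v,Z^v)$ that uses no broken edge. In the path for $\{s^*,t^*\}$, replace each edge $xy$ by $E_{xy}$, and add $M_s$ and $M_t$. The resulting subgraphs of $G(P,Z)$ are connected and pairwise disjoint. The subgraph for $\{s,t\}$ contains an edge $st$ only if the original path is the single edge $s^*t^*$ and $st$ lies on $E_{s^*t^*}$.
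\end{enumerate}
\end{lemma}

\begin{proof}
If $v\in T$, let $M_v$ be trivial. For $x\in S$, let $M_{f(x)}$ be trivial if $f(x)=x$, and let it be the segment of $E_{xy}$ from $f(x)$ to $x$ if $f(x)=u(x,y)$. These paths are disjoint. It remains to route $U:=T'\setminus f(S)$. Put $L_0:=Z_v+\spn{S}$. By hypothesis,
\begin{equation}\label{eq:room}
\codim L_0\ge\codim Z-1-|S|\ge|U|.
\end{equation}

We define a digraph $D$. From the vertex set of $G(P,Z)$, delete $v$ and $S$. For each edge $xy$ of $\Gamma$ with $x,y\in S$, delete also the inner vertices of $E_{xy}$ other than the stranded terminals. All the deleted vertices lie in $L_0$. The remaining vertices are of three kinds.
\begin{itemize}
\item A \textit{free} vertex is a stranded terminal or a vertex outside $\Sigma$. It sends an arc to each remaining vertex that is adjacent to it in $G(P,Z)$.
\item A \textit{sink} is a vertex of $V(\Gamma)\setminus S$. It sends no arcs.
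\item Any other vertex is an inner vertex of some $E_{xy}$. It sends arcs only to its remaining neighbours on that path.
\end{itemize}
Let $U_0$ be the set of free terminals and let $U_1:=U\setminus U_0$. Then $|U_0|=|T'\setminus\Sigma|+\sigma$.

By the maximality of $S$, no sink is a terminal. Consider the edges of $\Gamma$ whose paths carry terminals of $U_1$. None has an end in $S$, each carries just one terminal, and together they form a forest. Otherwise we could add to $S$ the other end of the edge, both ends of the edge, or the vertices of a cycle, respectively. Root each tree of the forest and move each terminal away from the root. This gives
\begin{equation}\label{eq:forest}
\text{$|U_1|$ disjoint directed paths from $U_1$ to the sinks that avoid $U_0$.}
\end{equation}

\begin{claim}\label{cl:separator}
Let $L\supseteq L_0$ be a subspace, and let $C\subseteq V(D)$ meet every directed path from $U$ to a sink outside $L$. If $L+\spn{C}\ne\R^{d+1}$, then $U_0\subseteq C$ and $U_1\subseteq L+\spn{C\setminus U_0}$.
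\end{claim}

\begin{claimproof}
Let $X$ be the set of vertices reachable from $U\setminus C$ in $D-C$. The sinks in $X$ lie in $L$. Let $w\in X$ be a nonfree inner vertex of some $E_{xy}$. Walking from $w$ along $E_{xy}$ in either direction, we arrive at a nonfree vertex of $C$, a vertex of $S$, or a sink in $L$. The two vertices so found, together with $v$, span a subspace containing $w$. Thus every nonfree vertex of $X$ lies in $L+\spn{C\setminus U_0}$. It now suffices to show that $X$ has no free vertex.

Suppose that $w\in X$ is free. Choose a linear function $\ell$ that vanishes on $L+\spn{C}$, is positive at some vertex, and has $\ell(w)\ge0$. Every positive vertex belongs to $D-C$, and every positive vertex of $X$ is free. By Lemma~\ref{lem:positive}, the positive vertices induce a connected subgraph of $G(P,Z)$, and $w$ is in this subgraph or is joined to it by an edge of $G(P,Z)$. Hence all positive vertices are in $X$ and are free. But $v$ has a positive neighbour, and this neighbour is a sink, a contradiction.
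\end{claimproof}

Suppose that a set $C$ with $|C|<|U|$ meets all directed paths from $U$ to the sinks. By \eqref{eq:room}, Claim~\ref{cl:separator} applies with $L=L_0$ and gives $U_0\subseteq C$. This contradicts \eqref{eq:forest}. By Menger's theorem, the gammoid defined by $U$ on the sinks has rank $|U|$.

Put $r:=|U_0|+\rk_{L_0}(U_1)\le|U|$. Let $L\supseteq L_0$, and let $C$ meet every directed path from $U$ to a sink outside $L$. Then
\[|C|+\dim(L/L_0)\ge r.\]
This follows from \eqref{eq:room} if $L+\spn{C}=\R^{d+1}$, and from Claim~\ref{cl:separator} otherwise. So the sinks outside $L$ have gammoid rank at least $r-\dim(L/L_0)$. By Theorem~\ref{thm:matroid}(ii), some $r$ sinks are independent in the gammoid and linearly independent modulo $L_0$. Extend them to a basis of the gammoid, and let $M_t$ $(t\in U)$ be the corresponding disjoint paths. Then
\[\rk_{Z_v}\{t^*:t\in T'\}\ge\rk_{Z_v}(S)+\rk_{L_0}(U_1)+|U_0|.\]
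Since $T'\cap\Sigma\subseteq L_0+\spn{U_1}$, this proves (i).

Let $xy$ be an unbroken edge of $G(P^v,Z^v)$. If $x,y\in S$, then $E_{xy}$ has no vertex in $D$. Otherwise, a path $M_t$ that contains an inner vertex of $E_{xy}$ follows $E_{xy}$ until it stops at $x$ or $y$. In both cases $E_{xy}$ meets only paths $M_t$ with $t^*\in\{x,y\}$. In particular, it contains only such terminals $t$. The paths $E_{xy}$ are internally disjoint, and each $M_t$ contains just one terminal, so (ii) follows.
\end{proof}

As a first consequence, terminals of high rank can be linked. In particular, affinely independent terminals always have a linkage.

\begin{proposition}\label{prop:rank}
Let $T$ consist of $k$ pairs of terminals in $G(P,Z)$, let $\gamma:=2k-\rk_Z(T)$, and let $\cB$ be a set of these pairs. If
\[\codim Z\ge2k+\gamma+|\cB|,\]
then $G(P,Z)$ has a linkage in which no pair of $\cB$ is joined by a single edge.
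\end{proposition}

\begin{proof}
We use induction on the number of nonpyramidal vertices of $P$.

\textbf{Suppose that every terminal is pyramidal.} Then partners are adjacent in $P$. The edge between them meets $Z$ only if they are dependent modulo $Z$, which happens for at most $\gamma$ pairs. At least $\codim Z-\rk_Z(T)\ge\gamma+|\cB|$ vertices lie outside $Z+\spn{T}$. By Remark~\ref{rmk:exit}, each of them is adjacent in $G(P,Z)$ to every terminal. Use one such vertex for each dependent pair and each pair in $\cB$, and use single edges for the other pairs.

\textbf{Suppose that a terminal $v$ is nonpyramidal.} As $|T'|=2k-1<\codim Z$, Lemma~\ref{lem:routing} applies. By (i), the new terminals, including the apex $v$, have rank at least $\rk_Z(T)+\sigma$ modulo $Z^v$. Add the cut pairs to $\cB$. There are at most $\sigma$ of them, so $\gamma+|\cB|$ does not increase. Remark~\ref{rmk:progress} and the induction hypothesis give a linkage in $G(P^v,Z^v)$.

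Both ends of a broken edge are new terminals, so such an edge could be used only as the whole path of a cut pair. This has been excluded. Lemma~\ref{lem:routing}(ii) now gives the required linkage in $G(P,Z)$.
\end{proof}

\section{Polytopes with many vertices: Proof of Theorem~\ref{thm:many}}

The cases $d=2,3$ ask only for connectedness, so let $d\ge4$ and $k:=\floor{d/2}$. The proof has four steps.
\begin{enumerate}
\item We find an iterated vertex figure $Q$ of $P$ that is large compared with its maximum degree.
\item We move the terminals to $Q$ and to a few further vertices, called hubs.
\item We apply Lemma~\ref{lem:routing} at a vertex of $Q$ far from the terminals. This makes the terminals independent.
\item We join the pairs that end up at hubs, using vertices that the other pairs do not need.
\end{enumerate}

\subsection{A large iterated vertex figure}
Put $\varphi(\Delta):=d\Delta^{k+2}+d^2\Delta^4$, and define
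\[N_2:=\varphi(2)+1,\qquad N_e:=\varphi(N_{e-1})+1\quad(3\le e\le d),\qquad N(d):=N_d.\]
Let $P$ have at least $N(d)$ vertices and put $Q_0:=P$. As long as $Q_i$ has dimension $e\ge3$ and has a vertex $v_{i+1}$ of degree at least $N_{e-1}$, put $Q_{i+1}:=Q_i/v_{i+1}$. Each $Q_i$ has at least $N_{d-i}$ vertices. The process stops at a polytope $Q:=Q_j$ with $j\le d-2$. If $\Delta$ is the maximum degree of $Q$, then $Q$ has more than $\varphi(\Delta)$ vertices.

The vertices of each $Q_i$ are identified with vertices of $P$. We speak of points of $P$ lying over points of $Q_i$ by composing the projections. Iterating the construction of the paths $E_{xy}$, we represent each edge of $Q_i$ by a path in $G(P)$ with exactly one point over each point of that edge.

Let $A:=\{v_1,\ldots,v_j\}$ and $F:=P\cap\spn{A}$. This is a face of dimension $j-1$. For $q\in V(Q)$, the points of $F$ and the points over $q$ together form a face $F_q$, of which $F$ is a facet. Let $H$ be the union of the following paths.
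\begin{enumerate}[{\rm (a)}]
\item For each edge $qq'$ of $Q$, the path $I_{qq'}$ that represents it.
\item For each $v_i\in A$ and $q\in V(Q)$, the path $I_{v_iq}$ that represents the edge $v_iq$ of $Q_{i-1}$. Apart from $v_i$, it lies over $q$ in each of $Q_i,\ldots,Q_j$. Hence, for fixed $q$, these paths meet only in $q$.
\item If $F$ is not a simplex, fix a vertex $h$ of $F$ outside $A$. For each $q\in V(Q)$, Lemma~\ref{lem:positive} applied to $F_q$ gives a path from $h$ to $q$ whose other vertices lie over $q$. Take this path up to its first vertex on a path from (b).
\end{enumerate}
We regard the empty face as a simplex. The \textit{hubs} are the vertices of $A$, together with $h$ when it is defined. Let $H_q$ be the part of $H$ lying over $q\in V(Q)$. The graphs $H_q$ are connected and pairwise disjoint, and each has an edge to every hub.

\subsection{Moving the terminals to $Q$ and the hubs}
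Take $k$ pairs of terminals in $P$. Let $W$ consist of $V(Q)$ and the hubs. Give weight $0$ to the vertices of $Q$, weight $1$ to those of $A$, and weight $2$ to $h$.

Since $2k\le d$, the theorems of Balinski and Menger give disjoint paths $J_t$ from the terminals to $W$, each meeting $W$ only in its last vertex. Choose them with the fewest edges outside $H$ and, subject to this, with the least total weight of their last vertices. Call these last vertices \textit{occupied}.

Let $G^*$ be the graph on $W$ with the following edges:
\begin{itemize}
\item the edges of $Q$, and the edges $aq$ with $a\in A$ and $q\in V(Q)$, provided that at least one end is unoccupied;
\item if $F$ is not a simplex, the edges $hq$ with $q\in V(Q)$ unoccupied;
\item if $F$ is a simplex, all edges between vertices of $A$.
\end{itemize}
Pair the occupied vertices in the same way as their terminals.

\begin{claim}\label{cl:minor}
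A linkage of the occupied vertices in $G^*$ yields a linkage of the terminals in $G(P)$.
\end{claim}

\begin{claimproof}
Follow a path of $H$ from an unoccupied $x\in W$ until it first meets some $J_t$, say at $w$, and suppose that it has met no other vertex of $W$. We could reroute $J_t$ from $w$ to $x$. By the choice of the paths, the part of $J_t$ after $w$ therefore lies in $H$, and its last vertex has weight at most that of $x$. We apply this three times.

First, if $q\in V(Q)$ is unoccupied, then no $J_t$ meets $H_q$. Otherwise some $J_t$ would continue from $H_q$ within $H$ to a hub, which has greater weight than $q$.

Second, if $q$ is unoccupied and $qq'$ is an edge of $Q$, then the first path $J_t$ met along $I_{qq'}$ from $q$, if there is one, ends at $q'$.

Third, let $a\in A$ be unoccupied and $q\in V(Q)$ occupied. The first path $J_t$ met along $I_{aq}$ from $a$ can end only at $q$ or $h$, and the weights exclude $h$.

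Represent an occupied vertex by its path $J_t$, an unoccupied $q\in V(Q)$ by $H_q$, and an unoccupied hub by itself. These connected sets are disjoint. Each edge of $G^*$ is realised by an edge of $P$ between the corresponding sets, or by an initial segment of $I_{qq'}$ or $I_{aq}$ as above. Here we use that $A$ is the vertex set of $F$ when $F$ is a simplex. The interiors of the segments are disjoint from one another and from the representing sets. The claim follows.
\end{claimproof}

From now on, the terminals are the occupied vertices of $G^*$.

\subsection{A distant vertex}
Let $R$ be the $j$-fold pyramid over $Q$ with set of apices $A$. It is a $d$-polytope. If $h$ is a terminal, choose an unoccupied $z\in V(Q)$ to stand in for $h$ in $R$. In either case we obtain $k$ pairs of terminals in $R$.

At most $d\Delta^{k+2}$ vertices of $Q$ are within distance $k+1$ in $G(Q)$ of one of these terminals. At most $d\Delta^2$ of the $2$-faces of $Q$ contain a terminal, and any two $2$-faces share at most two vertices. As $Q$ has more than $\varphi(\Delta)$ vertices, some $v\in V(Q)$ has the following properties:
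\begin{itemize}
\item its distance in $G(Q)$ from every terminal in $Q$ is at least $k+2$;
\item at most one $2$-face of $Q$ contains both $v$ and a terminal.
\end{itemize}

Apply Lemma~\ref{lem:routing} to $R$ and $v$ with $Z=0$, which is possible since $2k<d+1$. The $2$-faces of $R$ that meet $A$ are triangles. So the terminals in $\Sigma$ are those in $A$ and some $m\ge0$ inner vertices of a single path $E_{xy}$. The latter contribute $\min\{m,2\}$ to the rank. By the maximality of $S$, exactly $\max\{m-2,0\}$ of them are stranded. Lemma~\ref{lem:routing}(i) shows that the $2k$ new terminals are linearly independent.

Only $xy$ can be broken. Let $\cB$ consist of $\{x,y\}$ if this is one of the new pairs, and let $\cB$ be empty otherwise. Since $d+1\ge2k+1$, Proposition~\ref{prop:rank} gives a linkage in $R^v$, and this linkage uses no broken edge. Lemma~\ref{lem:routing}(ii) then gives disjoint connected subgraphs $L_{st}\supseteq M_s\cup M_t$ of $G(R)$, one for each pair.

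Call a terminal $t$ of $R$ \textit{short} if $M_t$ ends in $A$, and \textit{long} otherwise. If $h$ is a terminal of $G^*$, call it short and let $M_h$ be trivial. Every $M_t$ is a path in $G^*$. If $t$ is long, then $M_t$ runs in $G(Q)$ to a neighbour of $v$, so it has at least $k+2$ vertices. In this case let $t^+$ be its second vertex.

\subsection{Completing the linkage}
We now link the pairs of $G^*$. The stand-in $z$ belongs to none of them.

\textbf{Suppose that $s$ and $t$ are both long.} By Lemma~\ref{lem:routing}(ii) and the choice of $\cB$, the subgraph $L_{st}$ contains no edge $st$. Take a path from $s$ to $t$ in $L_{st}$. If it contains a vertex $a\in A$, replace it by $sat$. The result is a path in $G^*$ whose vertices lie in $L_{st}$.

\textbf{Suppose that $s$ is long and $t$ is short.} Go from $s$ to $s^+$, then to the hub at which $M_t$ ends, and then back along $M_t$.

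\textbf{Suppose that $s$ and $t$ are both short.} We must join the hubs at which $M_s$ and $M_t$ end. If $F$ is a simplex, these hubs are adjacent and the linkage is complete. Assume that $F$ is not a simplex. Every unoccupied vertex of $Q$ is adjacent in $G^*$ to all hubs. So it suffices to find $k$ unoccupied vertices of $Q$ that lie neither on the paths chosen above nor on the paths $M_t$ of the short terminals of $G^*$.

If some pair has exactly one long terminal $s$, take the vertices of $M_s$ after $s^+$. If $z$ is defined and long, take vertices of $M_z$.

In the remaining case some hub $b$ is unused: take $b=h$ if $h$ is unoccupied, and let $b$ be the end of $M_z$ otherwise. Since $|A|\le d-2<2k$, some terminal $s$ of $R$ is long. By the case assumption, $s\ne z$ and the partner $t$ of $s$ in $G^*$ is long. Replace the path of this pair by $s\,s^+\,b\,t^+\,t$, and take the vertices of $M_s$ after $s^+$.

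Thus $G^*$ has a linkage, and Claim~\ref{cl:minor} completes the proof of Theorem~\ref{thm:many}.\qed

\section{Arbitrary polytopes: Proof of Theorem~\ref{thm:all}}

Theorem~\ref{thm:all} follows from \eqref{eq:known} and the case $Z=0$ of the next statement.

\begin{theorem}\label{thm:subspace}
Let $k\ge1$. If $\codim Z\ge(5k-1)/2$, then any $k$ pairs of terminals in $G(P,Z)$ have a linkage in $G(P,Z)$.
\end{theorem}

Proposition~\ref{prop:rank} deals with terminals of high rank. When the rank is low, many vertices $v$ lie outside the span of the terminals, and we try to pass to $P^v$ without cutting a pair. The following lemma, proved in Section~\ref{sec:assignments}, describes the obstruction. For a family $\cF$ of pairs, let $T(\cF)$ be the set of its terminals.

\begin{lemma}\label{lem:family}
In the setting of Section~\ref{sec:routing}, let $\Lambda:=Z+\spn{T}$ and $v\notin\Lambda$. Suppose that $S$ admits an assignment and that every assignment on $S$ cuts a pair. Then there is a nonempty family $\cF$ of pairs with the following properties.
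\begin{enumerate}[{\rm (i)}]
\item For each $\cG\subseteq\cF$, we have $\rk_{Z+\spn{T(\cG)}}(T(\cF))\le\frac32|\cF\setminus\cG|$.
\item Each pair of $\cF$ is joined by a path of $G(P,Z)$ that lies in $\spn{T(\cF)\cup\{v\}}$ and has no inner vertex in $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:subspace}]
We use induction on $k$ and, for fixed $k$, on the number of nonpyramidal vertices. Put $n:=\codim Z$ and $\Lambda:=Z+\spn{T}$.

Let $k=1$. If $\rk_Z(T)=2$, apply Proposition~\ref{prop:rank}. Otherwise $\Lambda$ is a proper subspace, and we apply Lemma~\ref{lem:positive} to a function that vanishes on $\Lambda$. From now on let $k\ge2$, so that $n\ge2k+1$.

\textbf{Suppose that $\codim\Lambda<k$.} Then
\[2k-\rk_Z(T)\le3k-1-n\le n-2k,\]
and Proposition~\ref{prop:rank} gives a linkage.

\textbf{Suppose that $\codim\Lambda\ge k$.} Choose a set $X$ of $k$ vertices that are independent modulo $\Lambda$. Let $X_1$ be the set of nonpyramidal vertices in $X$, and put $b:=k-|X_1|$. By Remark~\ref{rmk:exit}, each vertex of $X\setminus X_1$ joins any pair by a path of length two. So we may assume that $X_1\ne\emptyset$.

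For $v\in X_1$, choose $S$ as in Lemma~\ref{lem:routing}. If some assignment on $S$ cuts no pair, apply that lemma with this assignment. The induction hypothesis gives a linkage in $G(P^v,Z^v)$. It cannot use a broken edge, so it yields a linkage in $G(P,Z)$. We may therefore assume that Lemma~\ref{lem:family} provides a family $\cF_v$ for each $v\in X_1$.

For $Y\subseteq X_1$, write $\cF_Y:=\bigcup_{v\in Y}\cF_v$. Choose a minimal nonempty $Y$ with $|\cF_Y|\le|Y|+b$. Such a set exists because $X_1$ satisfies the inequality. Every nonempty proper subset $Y'$ of $Y$ has $|\cF_{Y'}|\ge|Y'|+1$. Since the families are nonempty, Hall's condition holds on $Y$.

Put $\cH:=\cF_Y$ and $m:=|\cH|$. Match the vertices $v\in Y$ with distinct pairs, each taken from $\cF_v$. At most $b$ pairs of $\cH$ remain; match them with distinct vertices of $X\setminus X_1$. Let $X'$ be the set of the $m$ matched vertices. Join each pair of $\cH$ using its vertex $v$, by Lemma~\ref{lem:family}(ii) or by a path of length two. The inner vertices of this path lie in $(\Lambda+\spn{v})\setminus\Lambda$. Hence the $m$ paths are disjoint and avoid the other terminals. All of them lie in
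\[Z':=Z+\spn{T(\cH)}+\spn{X'}.\]

Add the families $\cF_v$ $(v\in Y)$ one at a time. At each step apply Lemma~\ref{lem:family}(i), with $\cG$ the set of pairs of $\cF_v$ already present. This gives $\rk_Z(T(\cH))\le3m/2$. With $k':=k-m$, we obtain
\[\codim Z'\ge n-5m/2\ge(5k'-1)/2.\]

If $k'=0$, we are done. Otherwise $\codim Z'\ge2k'$. By Remark~\ref{rmk:exit}, we can replace the remaining terminals that lie in $Z'$, one at a time, by neighbours outside $Z'$, keeping all $2k'$ terminals distinct. The induction hypothesis links these $k'$ pairs in $G(P,Z')$. Adding the edges to the replaced terminals and the $m$ paths in $Z'$ completes the linkage.
\end{proof}

\section{Assignments that cut a pair: Proof of Lemma~\ref{lem:family}}\label{sec:assignments}

Any three vertices of a $2$-face span a subspace containing that face. Since $v\notin\Lambda$, it follows that
\begin{equation}\label{eq:two}
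\text{each path $E_{xy}$ has at most two vertices in $\Lambda$.}
\end{equation}
Write $\bar t$ for the partner of a terminal $t$. Call an assignment on $S$ \textit{optimal} if it cuts as few pairs as possible. For an assignment $f$ and a nonterminal $x\in S$, put
\[O_f(x):=\{y\in S: u(x,y)\text{ is defined and }u(x,y)\ne f(y)\}.\]
For $z\in O_f(x)$, changing the value at $x$ to $u(x,z)$ gives an assignment. We call this a \textit{switch} at $x$. The current value $f(x)$ is itself $u(x,z)$ for some $z\in O_f(x)$.

\begin{claim}\label{cl:switch}
Let $f$ be optimal, and let $x\in S$ be a nonterminal such that $f(x)$ is in a cut pair. For each $y\in O_f(x)$ there is $z\in O_f(x)$ with $\overline{f(y)}=u(x,z)$. Switching $x$ to this terminal gives an optimal assignment that cuts the pair of $f(y)$.
\end{claim}

\begin{claimproof}
Let $z\in O_f(x)$, and switch $x$ to $u(x,z)$. This affects only the edges at $x$, and at most one cut pair arises from those edges. By optimality, the new assignment still has such a pair, and so it is optimal. Thus $\overline{u(x,z)}=f(y)$ for some edge $xy$ that is broken after the switch.

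If $u(x,y)=f(y)$, then this terminal would be the only inner terminal of $E_{xy}$, and $xy$ would not be broken. Hence $y\in O_f(x)$. The map $z\mapsto y$ is injective, so it is a permutation of $O_f(x)$.
\end{claimproof}

Fix an optimal $f$ and a cut pair $\{f(a),f(b)\}$. By \eqref{eq:two}, we can name the ends of the broken edge so that $a$ is not a terminal and $u(a,b)$ is stranded. Draw an arc from each nonterminal $x\in S$ to each vertex of $O_f(x)$. Let $S_0$ be the set of vertices reachable from $a$; it contains $a$ and $b$. Let $\cF$ be the family of pairs that meet $f(S_0)$.

Let $a=x_0,\ldots,x_r$ be a directed path. Apply Claim~\ref{cl:switch} at $x_0,\ldots,x_{r-1}$ in turn. This is possible because the value at $x_{i+1}$ is still $f(x_{i+1})$ when we switch at $x_i$. We obtain an optimal assignment $g$ that cuts the pair of $f(x_r)$ and satisfies
\begin{equation}\label{eq:shift}
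g(x_{i-1})=\overline{f(x_i)}\quad(1\le i\le r),\qquad g=f\text{ outside }\{x_0,\ldots,x_{r-1}\}.
\end{equation}

\begin{claim}\label{cl:count}
We have $|\cF|=|S_0|-1\ge2$ and $u(a,b)\in T(\cF)$. Every terminal of $T(\cF)$ lies in $S_0$ or on $E_{xy}$ for an edge $xy$ of $\Gamma$ with $x,y\in S_0$.
\end{claim}

\begin{claimproof}
The terminals in $f(S_0)$ lie as stated, by the definition of $S_0$, and $\overline{f(a)}=f(b)$. Let $y\in S_0\setminus\{a\}$. Take a directed path as above with $x_r=y$, and its assignment $g$. Then $\overline{f(y)}=u(x_{r-1},z)$, where $z$ is on the path or in $O_f(x_{r-1})$. In both cases $z\in S_0$. This proves the last assertion.

Suppose that $\overline{f(y)}=f(y')$ with $y'\in S_0\setminus\{a\}$. Since $g(x_{r-1})=f(y')$ and $g$ is injective, we have $y'=x_i$ for some $1\le i<r$. Then $g(x_{i-1})=f(y)=g(y)$, a contradiction. So $\{f(a),f(b)\}$ is the only pair contained in $f(S_0)$, and $|\cF|=|S_0|-1$.

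Finally, the permutation in the proof of Claim~\ref{cl:switch} shows that $\overline{u(a,b)}\in f(O_f(a))$. Thus the pair of $u(a,b)$ is in $\cF$. It differs from $\{f(a),f(b)\}$ because $u(a,b)$ is stranded.
\end{claimproof}

For a nonterminal $y\in S_0$, define $p(y)\in S_0$ by $f(y)=u(y,p(y))$.

\begin{claim}\label{cl:cycles}
Every cycle of the map $p$ has length two or three.
\end{claim}

\begin{claimproof}
Suppose that $y_1,\ldots,y_m$ is a cycle with $m\ge4$. Number it so that a shortest directed path from $a$ to the cycle ends at $y_1$. Continue this path through $y_2,\ldots,y_m$, and take $g$ as in \eqref{eq:shift}. Then $g(y_1)=\overline{f(y_2)}$, and $g(y_m)=u(y_m,y_1)$ is in a cut pair. In particular, $y_1\in O_g(y_m)$. Claim~\ref{cl:switch} gives $f(y_2)=u(y_m,z)$ for some $z$. But $f(y_2)$ is an inner vertex of $E_{y_2y_3}$, and $y_m\notin\{y_2,y_3\}$, a contradiction.
\end{claimproof}

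We now prove (i). Let $\cG\subseteq\cF$, and put
\[c:=|\cF\setminus\cG|,\qquad L:=\spn{T(\cG)\cup\{v\}},\qquad S_1:=\{y\in S_0:f(y)\notin T(\cG)\}.\]
We first show that
\begin{equation}\label{eq:span}
S_0\subseteq L+\spn{S_1}.
\end{equation}
Let $y\in S_0\setminus S_1$. If $y$ is a terminal, then $y\in L$. Otherwise $f(y)\in L$ is, modulo $v$, a combination of $y$ and $p(y)$ with positive coefficients, so $y\in L+\spn{p(y)}$. Iterating $p$, we reach a vertex of $S_1$, a terminal in $L$, or a cycle disjoint from $S_1$.

By Claim~\ref{cl:cycles}, the terminals assigned to such a cycle lie over two distinct points of a segment, or over interior points of the three sides of a triangle. Three such points are never collinear. In both cases the vertices of the cycle lie in $L$. This proves \eqref{eq:span}.

By Claim~\ref{cl:count} and its proof, $|S_1|=c$ if $\{f(a),f(b)\}\in\cG$, and $|S_1|=c+1$ otherwise. So $\rk_L(S_0)\le3c/2$, except possibly when $c=1$ and $S_1=\{a,b\}$. In that case $u(a,b)\in T(\cG)$, whence $b\in L+\spn{a}$ and $\rk_L(S_0)\le1$.

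Claim~\ref{cl:count} also gives $T(\cF)\subseteq\spn{S_0\cup\{v\}}$. Since $v\notin\Lambda$, we conclude that
\[\rk_{Z+\spn{T(\cG)}}(T(\cF))=\rk_{Z+L}(T(\cF))\le\rk_L(S_0)\le3c/2.\]

For (ii), take $\cG=\cF$ in \eqref{eq:span}. It shows that $\spn{T(\cF)\cup\{v\}}$ contains $S_0$, and hence every $E_{xy}$ with $x,y\in S_0$. By Claim~\ref{cl:count}, a terminal $t\in T(\cF)$ is a neighbour of $v$ in $S_0$, or an inner vertex of such a path for an edge $xy$ of $\Gamma$. In the latter case, by \eqref{eq:two}, one of the two segments from $t$ to the ends of $E_{xy}$ has no vertex in $\Lambda$ other than $t$.

So each $t\in T(\cF)$ is joined to $v$ by a path of $G(P,Z)$ that lies in $\spn{T(\cF)\cup\{v\}}$ and whose only vertex in $\Lambda$ is $t$. The union of the paths of two partners contains the path required in (ii).\qed

\begin{thebibliography}{99}

\bibitem{Bal61} M.~L. Balinski, \emph{On the graph structure of convex polyhedra in $n$-space}, Pacific J. Math. \textbf{11} (1961), 431--434.

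\bibitem{BuiPinUgo21} H.~T. Bui, G.~Pineda-Villavicencio, and J.~Ugon, \emph{The linkedness of cubical polytopes: The cube}, Electron. J. Combin. \textbf{28} (2021), P3.45.

\bibitem{FKMPW14} J.-O. Fr\"ohlich, K.~Kawarabayashi, T.~M\"uller, J.~Pott, and P.~Wollan, \emph{Linkages in large graphs of bounded tree-width}, arXiv preprint, 2014.

\bibitem{Gal85} S.~Gallivan, \emph{Disjoint edge paths between given vertices of a convex polytope}, J. Combin. Theory Ser. A \textbf{39} (1985), 112--115.

\bibitem{Gru03} B.~Gr\"unbaum, \emph{Convex polytopes}, 2nd ed., Springer, 2003.

\bibitem{Kal04} G.~Kalai, \emph{Polytope skeletons and paths}, Handbook of Discrete and Computational Geometry, 2nd ed., Chapman \& Hall/CRC, 2004.

\bibitem{LarMan70} D.~G. Larman and P.~Mani, \emph{On the existence of certain configurations within graphs and the $1$-skeletons of polytopes}, Proc. London Math. Soc. (3) \textbf{20} (1970), 144--160.

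\bibitem{Oxl11} J.~Oxley, \emph{Matroid theory}, 2nd ed., Oxford University Press, 2011.

\bibitem{PTWY24} G.~Pineda-Villavicencio, A.~Tritama, J.~Wang, and D.~Yost, \emph{A lower bound theorem for $d$-polytopes with $2d+2$ vertices}, arXiv preprint, 2024.

\bibitem{Sal67} G.~T. Sallee, \emph{Incidence graphs of convex polytopes}, J. Combin. Theory \textbf{2} (1967), 466--506.

\bibitem{ThoWol05} R.~Thomas and P.~Wollan, \emph{An improved linear edge bound for graph linkages}, European J. Combin. \textbf{26} (2005), 309--324.

\bibitem{WerWot11} A.~Werner and R.~F. Wotzlaw, \emph{On linkages in polytope graphs}, Adv. Geom. \textbf{11} (2011), 411--427. Statements are numbered as in arXiv:0710.3726.

\bibitem{Xue21} L.~Xue, \emph{A proof of Gr\"unbaum's lower bound conjecture for general polytopes}, Israel J. Math. \textbf{245} (2021), 991--1000.

\end{thebibliography}

\end{document}
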